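\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{ex*}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\MM}{\mathfrak M}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

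\title{On Chow Rings of Moduli of Sheaves on del Pezzo Surfaces and Mumford Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that generalized Mumford relations give a presentation of the integral Chow ring and cohomology ring of the moduli stack of semistable sheaves on an anticanonically polarized del Pezzo surface. For one-dimensional sheaves on the plane, this solves a problem of Kononov, Lim, Moreira and Pi. We deduce it from a presentation for moduli of modules over algebras of global dimension two.
\end{abstract}

\section*{Introduction}

The cohomology of the moduli space of stable bundles $F$ of coprime rank and degree on a curve is generated by tautological classes \cite{AB}. If $E$ runs through a family of semistable bundles of smaller slope, then the spaces $\Ext^1(F,E)$ form a vector bundle, and its Chern classes vanish above the rank. The resulting identities are the (generalized) Mumford relations. They are complete, as was shown by Kirwan \cite{Kir} in rank two and by Earl and Kirwan \cite{EK} in any rank. Our aim is to prove the corresponding statement for the projective plane and the other del Pezzo surfaces.

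On these surfaces, generators have long been known (cf.\ \cite{ES}, \cite{KW}, \cite{Mar}). For a fine moduli space, the rational ring is then determined by intersection numbers, but this does not provide generators for the ideal of relations. Chung and Moon \cite{CM} found a presentation for sheaves supported on plane quartics, and Pi and Shen \cite{PS} introduced Mumford relations for one-dimensional sheaves on $\PP^2$. The most extensive results are due to Kononov, Lim, Moreira and Pi \cite{KLMP}. They construct a system of geometric relations for one-dimensional sheaves and show by computer that it is complete in degree at most $4$ and for the moduli space $M_{5,2}$. It is \emph{not} complete for $M_{5,1}$. They ask whether the remaining relations can be obtained geometrically, so as to yield a theorem like that of Earl and Kirwan (cf.\ the first of the further directions in the introduction of \cite{KLMP}).

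Complete sets of relations are also known for quivers without relations (cf.\ \cite{Fr1}, \cite{FR}), for non-commutative Hilbert schemes \cite{Fr2} and for punctual Quot schemes of curves \cite{JL}. In all these cases, as for bundles on a curve, the moduli space is open in a smooth stack with known cohomology. This is not available on a surface, where the stack of all sheaves is singular.

This paper has two main results. Let $X$ be a del Pezzo surface polarized by $H=-K_X$, and let $\MM_v$ be the stack of semistable sheaves $F$ of class $v$, either of positive rank or of dimension one. Theorem \ref{thm:surface} states that $A^*(\MM_v)\cong H^*(\MM_v,\Z)$ is the polynomial ring in the tautological classes modulo the relations
\[
\int_Y c_j\big(\Ext^1(F,E)\big)=0,\qquad j>\rk\Ext^1(F,E).
\]
Here $E$ is a family, over a projective variety $Y$, of semistable objects whose slope lies strictly between those of $F(-H)$ and $F$. No coprimality is assumed. In positive rank, the test objects $E$ are semistable sheaves and the slope is the reduced Hilbert polynomial. This covers the Hilbert schemes of points. In dimension one, the test objects are semistable for a suitable Bridgeland stability condition. This answers the question of \cite{KLMP} in all degrees. Our list of relations is infinite, and we do not determine a minimal one. The second result, Theorem \ref{thm:modules}, implies the first. It is a presentation of the same kind for moduli of modules over an algebra of global dimension two, with framed quiver moduli as test families.

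In place of a stratification, we use an induction on the dimension vector which takes place in the polynomial ring itself. We write relations as Hall-type products, as Franzen does in \cite{Fr2}, and compute these products by residues in the manner of Joyce \cite{Joy}. Exchanging two residues produces a family of non-split extensions. We simplify this family by Langton's elementary modifications \cite{Lan}. The classes which remain are controlled by the diagonal argument of Ellingsrud and Str\o mme \cite{ES}.

The first section fixes the notation and contains the reduction of families. In the second section we prove the theorem on modules. The third section applies it to del Pezzo surfaces. We work over $\mathbb C$ throughout. Chow rings of quotient stacks are those of \cite{EG}, with integer coefficients.

\section{Notation and basic facts}

\subsection{Modules and tautological classes}

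Let $\Lambda$ be a finite-dimensional algebra of global dimension at most two, given by a quiver with vertex set $I$ and a minimal set of relations. Let $P_i$, $i\in I$, be the indecomposable projective modules. For $w\in\Z^I$ we put $|w|=\sum_i w_i$, and we order $\Z^I$ componentwise.

A \textbf{family} of modules $G$ over a scheme $Y$ consists of vector bundles $G_i$ with an action of $\Lambda$. For two families $G$ and $F$, the minimal bimodule resolution of $\Lambda$ gives a complex of vector bundles
\[
C^0(G,F)\to C^1(G,F)\to C^2(G,F)
\]
whose fibers compute $\Ext^*(G_y,F_y)$. Its terms have one summand $G_i^\vee\otimes F_j$ for each vertex, arrow and relation, respectively. Its class in $K^0(Y)$ is
\[
\pair{G,F}=\sum_{i,j}\chi_{ij}\,G_i^\vee\otimes F_j,
\]
where $(\chi_{ij})$ is the matrix of the Euler form $\chi$. We use the same formula for \textbf{virtual families}, that is, for $I$-tuples of classes in $K^0(Y)$. Note that $\pair{P_i,F}=F_i$.

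For $d\in\Z^I$, let $V=(V_i)$ be a tuple of formal virtual bundles of ranks $d_i$, and let
\[
\DD_d=\Z[\,c_j(V_i)\mid i\in I,\ j\ge1\,]
\]
be the graded polynomial ring in their Chern classes. Let $K$ be a virtual family over a projective scheme $Y$. Then $\pair{K,V}$ has rank $\chi(K,d)$, and $c_j\pair{K,V}$ is an integral polynomial in the Chern classes of the $K_i$ and the $V_i$. It can thus be integrated over a cycle on $Y$, with values in $\DD_d$. We write $\ctop$ for the Chern class whose degree is the rank.

\begin{defn*}
Let $J_d(K)\subseteq\DD_d$ be the ideal generated by all $\int_\xi c_j\pair{K,V}$ with $\xi\in A_*(Y)$ and $j>\chi(K,d)$.
\end{defn*}

This ideal is homogeneous. If $Y\neq\emptyset$ and $\chi(K,d)<0$, it contains $c_0=1$. By the Whitney formula,
\begin{equation}\label{eq:whitney}
J_d(K+K')\subseteq J_d(K)+J_d(K'),
\end{equation}
and modulo the right-hand side we have $\ctop\pair{K+K',V}\equiv\ctop\pair{K,V}\,\ctop\pair{K',V}$ after integration over any cycle.

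\subsection{Framed modules}\label{ss:framed}

Fix an additive map $\theta$ from $\Z^I$ to some $\mathbb R^n$, ordered lexicographically. Let $\FF$ be the class of modules all of whose submodules have $\theta\le0$. Let $\TT$ be the class of modules all of whose non-zero quotients have $\theta>0$. By the existence of Harder--Narasimhan filtrations, $(\TT,\FF)$ is a torsion pair. A module is \textbf{semistable} if it lies in $\FF$ and has $\theta=0$. Put
\[
\rho(w)=(-\theta(w),|w|),
\]
again with the lexicographic order. Then $\rho$ is positive on the non-zero objects of $\FF$ and negative on those of $\TT$.

\begin{defn*}
A \textbf{framed module} $E$ is a homomorphism $\varphi\colon P\to G$ with $P$ projective. Its dimension vector is that of $G$. It is \textbf{stable} if $G\in\FF$ and $\coker\varphi\in\TT$. In a family of framed modules, $P$ is constant. We put $K_E=P-G$.
\end{defn*}

The stable framed modules with given $P$ and dimension vector $w$ have a projective fine moduli scheme $N_w(P)$ (compare \cite{ER}). Indeed, they are modules of dimension vector $(1,w)$ over the one-point extension $\Lambda[P]$. Choose an integral linear form with the same signs as $\rho$ on the finitely many vectors $0\ne u$ with $0\le u\le w$, and extend it so that it vanishes on $(1,w)$. Our condition is then equivalent to both stability and semistability in the sense of King, and \cite[Prop.\ 4.3, 5.3]{King} apply. The construction as a quotient shows that
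\begin{equation}\label{eq:dim}
\dim N_w(\Lambda^k)\le k|w|+\mathrm{const},
\end{equation}
with a constant independent of $k$.

For $E=(\varphi\colon P\to G)$ and a module $F$, consider the complex
\[
C^0(G,F)\to C^1(G,F)\oplus\Hom(P,F)\to C^2(G,F),
\]
where the map to $\Hom(P,F)$ evaluates a cochain on the images of fixed generators of $P$. Its cohomology groups are $\Hom(\coker\varphi,F)$, the space of extensions of $E$ by $(0\to F)$, and $\Ext^2(G,F)$. If $E$ is stable and $F\in\FF$, the first of these vanishes. For families of such objects, $C^0$ is therefore a subbundle of the middle term. Dividing by it, we obtain a map of vector bundles
\begin{equation}\label{eq:B}
B^0(E,F)\to B^1(E,F)\qquad\text{with}\qquad B^0-B^1=\pair{K_E,F}.
\end{equation}

\begin{ex*}
Take vertices $2,1,0$, arrows $x_1,x_2\colon2\to1$ and $y_1,y_2\colon1\to0$, and the relation $y_1x_2=y_2x_1$. Let $\theta(w)=w_2-w_0$ and $d=(1,1,1)$. A module of dimension vector $d$ is semistable if and only if $x\neq0$ and $y\ne0$. These modules are parametrized by $\PP^1$, with the family $(G_2,G_1,G_0)=(\OO(-2),\OO(-1),\OO)$. The unit section of $G_0$ defines a family $E=(P_0\to G)$ of stable framed modules.
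\end{ex*}

\subsection{A reduction of families}

We shall need the results of this subsection in several categories. Consider either the modules over some finite-dimensional algebra or the coherent sheaves on a smooth projective variety $X$. Families are flat. The \textbf{type} of an object is its dimension vector or its Hilbert polynomial, respectively. A \textbf{characteristic class} $\alpha(E)$ of a family is a polynomial in the Chern classes of the bundles $E_i$, or of the complexes $R\pi_*(E\otimes x)$ with $x\in K^0(X)$.

Let $(\TT,\FF)$ be a torsion pair. Let $\rho$ be an additive function of the type, with values in a totally ordered abelian group, which is negative on the non-zero objects of $\TT$ and positive on those of $\FF$. We write $0\to E^+\to E\to E^-\to0$ for the sequence with $E^+\in\TT$ and $E^-\in\FF$, and call $\rho(E^-)$ the \textbf{height} of $E$.

\begin{lem}\label{lem:height}
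\begin{enumerate}
\item[(a)] Every quotient $Q$ of $E$ has $\rho(Q)\le\rho(E^-)$, with equality only for the quotient $E^-$.
\item[(b)] If $0\to Q\to E\to E_1\to0$ is non-split with $Q\in\FF$ and $E_1\in\TT$, then $E$ has height less than $\rho(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The image $Q'$ of $E^+$ in $Q$ lies in $\TT$, and the kernel $U$ of $E^-\to Q/Q'$ lies in $\FF$. We have $\rho(Q)=\rho(E^-)+\rho(Q')-\rho(U)$.

(b) The kernel $U$ of $Q\to E^-$ lies in $\FF$, and its cokernel $C$ is a quotient of $E_1$. Hence $\rho(E^-)=\rho(Q)-\rho(U)+\rho(C)\le\rho(Q)$. In case of equality, $Q\to E^-$ is an isomorphism and the sequence splits.
\end{proof}

Let $\WW$ be a class of objects closed under extensions and under $E\mapsto E^\pm$. Assume that, as $E\in\WW$ ranges over the objects of a fixed type, only finitely many types of $E^-$ occur. For modules this is automatic.

\begin{prop}\label{prop:red}
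Let $E$ be a family in $\WW$ over a projective variety $Y$, with fibers of height at most $h$. There are finitely many projective varieties $Y_l$, integers $n_l$, and families $E_l$ in $\WW\cap\TT$ and $Q_l$ in $\WW\cap\FF$ over $Y_l$, such that $E_l\oplus Q_l$ has the same numerical class as $E$, we have $\rho(Q_l)\le h$, and
\[
\int_Y\alpha(E)=\sum_l n_l\int_{Y_l}\alpha(E_l\oplus Q_l)
\]
for every characteristic class $\alpha$.
\end{prop}

\begin{proof}
We may assume that $h$ is the maximal height of a fiber. It ranges over a finite set, so we can argue by induction on $h$. For $h=0$, all fibers lie in $\TT$.

Let $h>0$. Let $Z$ be the disjoint union of the relative Quot schemes of $E$ for the types of those $E_y^-$ which have $\rho=h$. By Lemma \ref{lem:height}(a), a non-empty fiber of $Z\to Y$ has the single point $E_y^-$. Its tangent space is $\Hom(E_y^+,E_y^-)=0$. So the proper map $Z\to Y$ is a closed immersion onto the locus of height $h$. Over $Z$ we have a sequence of families $0\to E_1\to E_Z\to Q\to0$ with $E_1$ in $\WW\cap\TT$ and $Q$ in $\WW\cap\FF$. If $Z=Y$, we are done.

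Otherwise, let $M$ be the blow-up of $Y\times\PP^1$ along $Z\times\{0\}$, with exceptional divisor $D$. Put $\widetilde E=\ker(E_M\to Q_D)$. This family is flat, as $Q_D$ has Tor-dimension one over $M$. On $D$ it is an extension
\[
0\to Q_D\otimes\OO_D(-D)\to\widetilde E|_D\to(E_1)_D\to0.
\]
The fiber of $M$ over $\infty$ is $Y$. The fiber over $0$ is $D+Y'$, where $Y'$ is the blow-up of $Y$ along $Z$. With $E'=\widetilde E|_{Y'}$ we obtain
\[
\int_Y\alpha(E)=\int_{Y'}\alpha(E')+\int_D\alpha\big((E_1)_D\oplus Q_D(-D)\big).
\]
The components of $D$ contribute terms of the required form. It remains to show that the fibers of $E'$, which lie in $\WW$, have height less than $h$. This is clear away from $D$. At a point $y\in D\cap Y'$, it suffices by Lemma \ref{lem:height}(b) to show that the above extension does not split.

Let $(A,\mathfrak m)$ be the local ring of $Y'$ at $y$, and pull everything back to $A$. The ideal of $Z$ generates a principal ideal $(f)$ with $f\ne0$, and $E'=\ker(E\to Q)$. The inclusion $Q_y\to E'_y$ sends the image $\bar g\in Q_y$ of a local section $g$ of $E$ to the class of $fg$. A splitting would give a surjection $r\colon E'\to Q_y$ with $r(fg)=\bar g$. Put $\widetilde Q=E/\ker r$. It is annihilated by $f\mathfrak m$, the quotient $\widetilde Q/f\widetilde Q=Q$ is flat over $A/(f)$, and multiplication by $f$ is an isomorphism $\widetilde Q/\mathfrak m\widetilde Q\to f\widetilde Q$. By the local criterion, $\widetilde Q$ is flat over $A/f\mathfrak m$. Hence $\operatorname{Spec}(A/f\mathfrak m)\to Y$ factors through $Z$. This means $f\in f\mathfrak m$, a contradiction.
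\end{proof}

We return to the setting of Subsection \ref{ss:framed}. Homomorphisms $P\to G$ between arbitrary $\Lambda$-modules are the modules over a triangular matrix algebra. Those with cokernel in $\TT$ and those of the form $0\to G$ with $G\in\FF$ form a torsion pair, for which $(-|\dim P|,\rho(G))$ has the required signs. The height of a framed module is thus identified with the height of its cokernel. Let $\WW$ be given by the condition $G\in\FF$. As $P$ is never modified in the above proof, we get:

\begin{cor}\label{cor:red}
Let $E=(P\to G)$ be a family of framed modules over a projective scheme, with $G$ in $\FF$ and with fibers of height less than $r$. For every cycle $\eta$ there is an identity
\[
\int_\eta\alpha(K_E)=\sum_l n_l\int_{Y_l}\alpha(K_{E_l}-Q_l),
\]
valid for all $\alpha$. Here $E_l$ is a family of stable framed modules with the same $P$, and $Q_l$ is a family in $\FF$ with $\rho(Q_l)<r$. The dimension vectors of $E_l$ and $Q_l$ add up to that of $E$.
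\end{cor}

\section{A presentation of the Chow ring for moduli of modules}

\subsection{Relations from framed moduli}

Let $J_d\subseteq\DD_d$ be the sum of the ideals $J_d(K_E)$, where $E$ runs through the universal families on the schemes $N_w(P)$. It contains $J_d(K_E)$ for every family of stable framed modules over a projective scheme. The framed modules $P_i\to0$ are stable. So $J_d$ contains $c_j(V_i)$ for $j>d_i$, and it is the unit ideal unless $d\ge0$.

\begin{thm}\label{thm:modules}
Let $d\ge0$ with $\theta(d)=0$, and let $\MM_d$ be the stack of semistable modules of dimension vector $d$. Assume that
\begin{enumerate}
\item[(A)] the module $\Lambda$ lies in $\FF$, and
\item[(B)] $\Ext^2(G,F)=0$ for all $G\in\FF$ and all $F$ in $\MM_d$.
\end{enumerate}
Then $\MM_d$ is smooth, and sending $V$ to the universal family gives isomorphisms
\[
\DD_d/J_d\cong A^*(\MM_d)\cong H^*(\MM_d,\Z).
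\]
\end{thm}

\begin{ex*}[continued]
Condition (A) is immediate. Condition (B) holds because $F_1^{2}\to F_0$ is onto. Put $t_i=c_1(V_i)$, and let $\zeta$ be the class of a point of $\PP^1$. In $K$-theory we find $\pair{K_E,V}=V_0+V_1(3)-V_2(2)$, which has rank one. Modulo the higher Chern classes of the $V_i$,
\[
\int_{\PP^1}c_2\pair{K_E,V}=\int_{\PP^1}(t_0-t_2-2\zeta)(t_1-t_2+\zeta)=t_0-2t_1+t_2.
\]
A single stable framed module $P_1\to G_y$ gives $(t_1-t_2)^2$ in the same way. These two classes present the Chow ring of $\MM_d\cong\PP^1\times B\mathbb G_m$. The linear one is not a relation for the underlying quiver, whose moduli space is $\PP^1\times\PP^1$.
\end{ex*}

\subsection{A residue computation}

For a virtual bundle $B$ of rank $b$, put $e_z(B)=\sum_{j\ge0}c_j(B)z^{b-j}$. This is multiplicative in $B$, and $e_z(B\otimes L)=e_{z+c_1(L)}(B)$ for a line bundle $L$. We denote the coefficient of $z^{-1}$ by $\Res_z$. The generators of $J_d(K)$ are thus the classes $\Res_z z^m\int_\xi e_z\pair{K,V}$ with $m\ge0$.

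Let $G$ be a family in $\FF$ of dimension vector $w\ne0$ over a projective scheme $Y$. Write $G_z$ for its twist by a formal line bundle with first Chern class $-z$. For $\xi\in A_*(Y)$ and $m\ge0$, define
\[
\Psi_{\xi,m}\colon\DD_{d-w}\to\DD_d,\qquad
\Psi_{\xi,m}(\beta)=\Res_z\,z^m\int_\xi\beta(V-G_z)\,e_z\pair{-G,V}.
\]
Here $\beta(V-G_z)$ is obtained by substitution, and it is a polynomial in $z$.

\begin{lem}\label{lem:span}
The ideal $J_d(-G)$ is the sum of the images of the maps $\Psi_{\xi,m}$.
\end{lem}

\begin{proof}
The images clearly lie in $J_d(-G)$. Conversely, let $\gamma\in\DD_d$. Apply the Whitney formula to $V=(V-G_z)+G_z$. It expresses $\gamma(V)$ as a sum of terms $\beta(V-G_z)z^a\alpha(G)$ with $a\ge0$. Hence $\gamma\cdot\Res_z z^m\int_\xi e_z\pair{-G,V}$ is a sum of terms $\Psi_{\alpha(G)\cap\xi,\,m+a}(\beta)$.
\end{proof}

\begin{lem}\label{lem:exchange}
Let $E'$ be a family of stable framed modules over a projective scheme $Y'$. There is a family $E$ of framed modules over a projective scheme $W$, whose fibers are non-split extensions of fibers of $E'$ by fibers of $(0\to G)$, with the following properties.
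\begin{enumerate}
\item[(a)] We have $\Psi_{\xi,m}\big(J_{d-w}(K_{E'})\big)\subseteq J_d(K_{E'})+J_d(K_E)$.
\item[(b)] If $\chi(K_{E'},w)>m+1-\chi(w,d)$, then for every $\xi'\in A_*(Y')$ there is a cycle $\eta\in A_*(W)$ with
\[
\Psi_{\xi,m}\Big(\int_{\xi'}\ctop\pair{K_{E'},V}\Big)\equiv\int_\eta\ctop\pair{K_E,V}\pmod{J_d(K_E)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider the map \eqref{eq:B} for the pair $(E',G)$ on $Y\times Y'$, and put $B=B^0-B^1=\pair{K_{E'},G}$. Let $\PP(B^0)$ be the bundle of lines in $B^0$, let $\zeta=c_1(\OO(1))$, and let $W$ be the zero scheme of $\OO(-1)\to B^1$. Locally on $W$, the tautological section of $B^0(1)$ lifts to a cocycle, which defines an extension of $E'$ by $(0\to G(1))$. Two lifts differ by the coboundary of a unique section of $C^0(1)$. So the local extensions glue to a family $E$. Its fibers are non-split, and $K_E=K_{E'}-G(1)$.

Apply the localized top Chern class of $B^1(1)$ to the pull-back of $\xi\times\xi'$ (cf.\ \cite[14.1]{Ful}). This gives a cycle $\eta_0$ on $W$. By the definition of Segre classes,
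\begin{equation}\label{eq:segre}
\int_{\eta_0}g(\zeta)=\int_{\xi\times\xi'}\Res_u\,g(u)\,e_u(-B)
\end{equation}
for every power series $g$ whose coefficients are characteristic classes on $Y\times Y'$.

In both parts of the lemma we have to apply $\Psi_{\xi,m}$ to a class
\[
\beta=\gamma\cdot\Res_y\,y^n\int_{\xi'}e_y\pair{K_{E'},V}\in\DD_{d-w}.
\]
In (a) we have $n\ge0$. In (b) we have $n=-1$ and $\gamma=1$. As $e_y\pair{K_{E'},V-G_z}=e_y\pair{K_{E'},V}\,e_{y-z}(-B)$, we obtain
\[
\Psi_{\xi,m}(\beta)=\int_{\xi\times\xi'}\Res_z\Res_y\,f(z,y)\,e_{y-z}(-B),
\]
where the powers of $y-z$ are expanded for $|y|>|z|$ and
\[
f(z,y)=z^my^n\,\gamma(V-G_z)\,e_z\pair{-G,V}\,e_y\pair{K_{E'},V}.
\]
We may take all data to be homogeneous and discard the elements of $\DD_d$ whose degree exceeds that of $\Psi_{\xi,m}(\beta)$. Then $f$ and $e_u(-B)$ are Laurent polynomials.

For a Laurent polynomial $f$ and $l\in\Z$, we have
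\[
\Res_z\Res_y\,f(z,y)\Big((y-z)^l\big|_{|y|>|z|}-(y-z)^l\big|_{|z|>|y|}\Big)=\Res_y\Res_u\,f(y-u,y)\,u^l,
\]
where $f(y-u,y)$ is expanded as a power series in $u$. Indeed, both sides vanish for $l\ge0$. For $l=-1$, the bracket is $\sum_{a\in\Z}z^ay^{-a-1}$, and the remaining cases follow by differentiating it in $z$.

Therefore $\Psi_{\xi,m}(\beta)=R_1+R_2$. Here $R_1$ is the same double residue, expanded for $|z|>|y|$. By \eqref{eq:segre} and $e_{y-\zeta}\pair{-G,V}=e_y\pair{-G(1),V}$, the other term is
\[
R_2=\Res_y\int_{\eta_0}y^n(y-\zeta)^m\,\gamma(V-G_{y-\zeta})\,e_y\pair{K_E,V}.
\]

Let $n\ge0$. Then $R_2\in J_d(K_E)$. In $R_1$, the only factor containing negative powers of $y$ is $e_y\pair{K_{E'},V}$, so $R_1\in J_d(K_{E'})$. This proves (a).

In (b), the exponents of $z$ occurring in $R_1$ are at most $m-\chi(w,d)-\chi(K_{E'},w)<-1$. Hence $R_1=0$. The formula for $R_2$ gives the claim with $\eta=(-\zeta)^m\cap\eta_0$.
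\end{proof}

\subsection{Completeness of the relations}

From now on we assume (A). Condition (B) will be used only in the last step. Put
\[
J_d^{<r}=J_d+\sum_G J_d(-G),
\]
where $G$ runs through the families in $\FF$ over projective schemes with $\rho(G)<r$. By Lemma \ref{lem:height}(b), the fibers of the family $E$ in Lemma \ref{lem:exchange} have height less than $\rho(w)$. Their underlying modules lie in $\FF$. Corollary \ref{cor:red} and \eqref{eq:whitney} thus give $J_d(K_E)\subseteq J_d^{<\rho(w)}$. It follows that
\begin{equation}\label{eq:drop}
\Psi_{\xi,m}(J_{d-w})\subseteq J_d^{<\rho(w)}.
\end{equation}

\begin{lem}\label{lem:finite}
Let $d\ge0$. In the definition of $J_d^{<r}$, it suffices to take families of dimension vector $w\le d$. If $d\ne0$, then $J_d^{<r}=\DD_d$ for large $r$.
\end{lem}

\begin{proof}
Suppose that $G$ has dimension vector $w$ with $w_i>d_i$. Take $E'=(P_i\to0)$ over a point. Then $J_{d-w}(K_{E'})$ is the unit ideal. Lemmas \ref{lem:span} and \ref{lem:exchange} give $J_d(-G)\subseteq J_d+J_d(K_E)$, where $E$ has dimension vector $w$. By Corollary \ref{cor:red}, this is contained in $J_d+\sum_lJ_d(-Q_l)$, with $\dim Q_l\le w$ and $\rho(Q_l)<\rho(w)$. In particular $|\dim Q_l|<|w|$, and the first claim follows by induction on $|w|$.

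If $d_i>0$, then $P_i\in\FF$ by (A), and $J_d(-P_i)$ is the unit ideal because $\chi(-P_i,d)<0$.
\end{proof}

So the ideals $J_d^{<r}$ form a finite filtration leading from $J_d$ to $\DD_d$.

\begin{prop}\label{prop:unit}
If $\theta(d)>0$, then $J_d=\DD_d$.
\end{prop}

\begin{proof}
We may assume $d\ge0$ and use induction on $|d|$. Let $G$ be a family in $\FF$ of dimension vector $w$ with $0\ne w\le d$. Then $\theta(d-w)>0$, whence $J_{d-w}=\DD_{d-w}$. Lemma \ref{lem:span} and \eqref{eq:drop} give $J_d(-G)\subseteq J_d^{<\rho(w)}$. So all steps of the filtration coincide.
\end{proof}

For $k\ge1$, let $E$ be the universal family on $N_d(\Lambda^k)$, and define
\[
\kappa_d^k\colon A_*\big(N_d(\Lambda^k)\big)\to\DD_d,\qquad\xi\mapsto\int_\xi\ctop\pair{K_E,V}.
\]

\begin{prop}\label{prop:span}
Let $d\ge0$ with $\theta(d)=0$, and fix a degree $\delta$. For all sufficiently large $k$, the degree $\delta$ part of $\DD_d$ is contained in $J_d+\operatorname{im}\kappa_d^k$.
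\end{prop}

\begin{proof}
We use induction on $|d|$. For $d=0$, the ideal $J_0$ contains all generators of $\DD_0$, and $1\in\operatorname{im}\kappa_0^k$.

Let $d\ne0$. In degree $\delta$, each step of the filtration is a finitely generated abelian group. By Lemmas \ref{lem:span} and \ref{lem:finite}, it is therefore enough to fix a family $G$ in $\FF$ of dimension vector $w$ with $0\ne w\le d$, together with homogeneous data $\xi,m,\beta$ giving an element of degree $\delta$, and to prove
\[
\Psi_{\xi,m}(\beta)\in J_d^{<\rho(w)}+\operatorname{im}\kappa_d^k\qquad\text{for all large }k.
\]
If $\theta(w)<0$, this follows from Proposition \ref{prop:unit} and \eqref{eq:drop}.

Let $\theta(w)=0$. By induction and \eqref{eq:drop}, we may replace $\beta$ with $\kappa_{d-w}^k(\xi')$ for a cycle $\xi'$ depending on $k$. The universal family $E'$ on $N_{d-w}(\Lambda^k)$ has $\chi(K_{E'},w)=k|w|-\chi(d-w,w)$. So Lemma \ref{lem:exchange}(b) applies for large $k$. Combining it with Corollary \ref{cor:red}, we see that modulo $J_d^{<\rho(w)}$ our element is an integral combination of classes
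\[
\int_{Y_l}\ctop\pair{K_{E_l},V}\cdot\ctop\pair{-Q_l,V}
\]
of degree $\delta$. Here $Q_l$ has some dimension vector $u\le d$, and $E_l$ is pulled back from $N_{d-u}(\Lambda^k)$.

If $u=0$, this class lies in the image of $\kappa_d^k$. If $u\neq0$, the first factor has total degree $k|d|-\chi(d-u,d)$. Its terms of degree at most $\delta$ in $\DD_d$ involve characteristic classes of $E_l$ of degree at least $k|d|-\chi(d-u,d)-\delta$. By \eqref{eq:dim}, this exceeds $\dim N_{d-u}(\Lambda^k)$ for large $k$. These classes vanish in singular cohomology, so the integral is zero. Only finitely many $u$ occur, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modules}]
By (B), we have $\Ext^2(F,F)=0$ on $\MM_d$. So $\MM_d$ is smooth of dimension $-\chi(d,d)$, or empty. Let $F$ be its universal family, and let $E$ be a family of stable framed modules over $Y$. By (B), the map \eqref{eq:B} on $Y\times\MM_d$ is surjective. Its kernel $\mathcal E$ is a vector bundle of class $\pair{K_E,F}$. Hence $J_d$ maps to zero in $A^*(\MM_d)$.

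The scheme $N=N_d(\Lambda^k)$ is open in the vector bundle $\Hom(\Lambda^k,F)$ over $\MM_d$. It contains the surjective maps, so its complement has codimension at least $k+1-\max_id_i$. In any given degree, $\MM_d$ and $N$ thus have the same Chow group and the same cohomology for large $k$. Moreover, $N$ is smooth and projective of dimension $k|d|-\chi(d,d)$.

On $N\times N$, let $\varphi_a\colon\Lambda^k\to G_a$, $a=1,2$, be the two universal families. Form $\mathcal E$ for $\varphi_1$ and $G_2$. Its rank is $\dim N$. The cocycle $(0,\varphi_2)$ is a section of $\mathcal E$, whose zero scheme represents homomorphisms $g\colon G_1\to G_2$ with $g\varphi_1=\varphi_2$. The cokernel of such a $g$ is semistable. It also lies in $\TT$, being a quotient of $\coker\varphi_2$. Hence $g$ is an isomorphism, and the zero scheme is the diagonal.

So the class of the diagonal is $\ctop(\mathcal E)$. Letting it act as a correspondence, we see that the composition
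\[
A_*(N)\xrightarrow{\ \kappa_d^k\ }\DD_d\longrightarrow A^*(N)
\]
is the identity. In particular, $\DD_d\to A^*(N)$ is surjective. Let $\alpha$ be an element of degree $\delta$ in its kernel. For large $k$, Proposition \ref{prop:span} gives $\alpha\equiv\kappa_d^k(\xi)$ modulo $J_d$. Restriction to $N$ yields $\xi=0$, whence $\alpha\in J_d$. This proves the first isomorphism.

Finally, the class of the diagonal is a sum of products $a_i\times b_i$ of algebraic classes. Every class $x$, in the Chow ring or in integral cohomology, then equals $\sum_i(\int_Nxa_i)\,b_i$. So the cycle map of $N$ is bijective.
\end{proof}

\section{Sheaves on del Pezzo surfaces}

\subsection{Mumford relations}

Let $X$ be a del Pezzo surface and $H=-K_X$. Let $v\in K^0(X)$ be the class of a Gieseker semistable sheaf of positive rank or of dimension one. Let $\MM_v$ be the stack of all semistable sheaves of this class, with universal sheaf $\mathbb F$.

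For a basis $(x_i)$ of $K^0(X)$, let $\DD_v$ be the polynomial ring over $\Z$ in the Chern classes of formal virtual bundles $V_i$ of rank $-\chi(v,x_i)$. It maps to $A^*(\MM_v)$ by $V_i\mapsto-\RHom(\mathbb F,x_i)$. By the Whitney formula, it does not depend on the basis. Rationally, it is the usual algebra of descendents.

A family of objects over a projective scheme $Y$ is a perfect complex $E$ on $Y\times X$, with fibers of some class $w$. As $X$ has a full exceptional collection, we can write $[E]=\sum_i k_i\boxtimes x_i$. Then
\[
-\RHom(\mathbb F,E)=\sum_ik_i\otimes V_i.
\]
Let $I(E)\subseteq\DD_v$ be the ideal generated by the classes $\int_\xi c_j(-\RHom(\mathbb F,E))$ with $\xi\in A_*(Y)$ and $j>-\chi(v,w)$.

To specify the test objects, we use an abelian category $\CC$ with a slope function $\nu$.

\emph{Positive rank.} If $\rk v>0$, let $\CC$ be the category of coherent sheaves. Let $\nu$ be the Hilbert polynomial divided by the rank. Polynomials are ordered by their values at large arguments.

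\emph{Rank zero.} If $\rk v=0$, put $(r,c,e)=(H^2\mathrm{ch}_0,\,H\cdot\mathrm{ch}_1,\,\mathrm{ch}_2)$ and $\mu=c/r$. For rational numbers $s$ and $t>0$, let $\CC=\mathrm{Coh}^s$ be the heart generated by the sheaves with $\mu_{\min}>s$ and the shifts by one of the sheaves with $\mu_{\max}\le s$. Put
\[
\nu=\frac{e-\frac12(s^2+t^2)\,r}{c-sr}.
\]
This is the slope of the standard Bridgeland stability condition (cf.\ \cite{Bri}, \cite{ArB}). Twisting by $H$ replaces $s$ with $s+1$ and adds $1$ to $\nu$. We shall use the large volume limit in the following form (cf.\ \cite[Sect.\ 14]{Bri}, \cite{Mac}, \cite[Sect.\ 6]{MS}).
\begin{quote}
(L) Let $w$ be the class of a Gieseker semistable sheaf of positive rank or of dimension one. There is a number $t_0$ such that, for all $t\ge t_0$ and all $s<\mu(w)\le+\infty$, the $\nu$-semistable objects of class $w$ in $\mathrm{Coh}^s$ are precisely the Gieseker semistable sheaves.
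\end{quote}

In both cases, $\nu$ is a quotient $\mathrm{num}/\mathrm{den}$ of additive functions, and Harder--Narasimhan filtrations exist. The denominator is non-negative. If it vanishes on a non-zero object, then the numerator is positive and $\nu=+\infty$. We put $\theta_\lambda=\mathrm{num}-\lambda\cdot\mathrm{den}$. We write $\CC_{<\lambda}$ for the objects all of whose Harder--Narasimhan slopes are less than $\lambda$, and similarly for the other inequalities.

\begin{thm}\label{thm:surface}
If $\rk v=0$, choose $s$ and $t$ as in Lemma \ref{lem:tilt} below. Let $I_v$ be the sum of the ideals $I(E)$, where $E$ runs through the families of $\nu$-semistable objects of $\CC$ over projective varieties with
\[
\nu\big(v(-H)\big)<\nu(E)<\nu(v).
\]
Then $\DD_v/I_v\cong A^*(\MM_v)\cong H^*(\MM_v,\Z)$.
\end{thm}

\begin{cor}\label{cor:fine}
Suppose that all semistable sheaves of class $v$ are stable and that $\chi(v,x)=1$ for some $x\in K^0(X)$. Then the Chow ring of the fine moduli space $M_v$ is the quotient of $\DD_v$ by $I_v$ and $c_1(\RHom(\mathbb F,x))$.
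\end{cor}

\begin{proof}
Scalar automorphisms act with weight $-1$ on $\det\RHom(\mathbb F,x)$. So $M_v$ is the complement of the zero section in this line bundle over $\MM_v$.
\end{proof}

\subsection{From sheaves to modules}

The description of semistable sheaves by modules goes back to Dr\'ezet and Le Potier \cite{DLP}; for its formulation in terms of hearts, see \cite{ABCH}. We need a version which also keeps track of the class $\FF$.

Let $n=\rk K^0(X)$. A \textbf{geometric helix} is a sequence of sheaves $(T_i)_{i\in\Z}$ such that $T_{i+n}=T_i(H)$, any $n$ consecutive members form a full exceptional collection, and $\Ext^k(T_i,T_j)=0$ for $k\ne0$ and $i\le j$. Geometric helices exist on every del Pezzo surface \cite{BS}. Their members are $\mu$-stable vector bundles (cf.\ \cite[Prop.\ 4.26]{NV}, \cite[Thm.\ 8.1]{BS}). For $0<j-i<n$, Riemann--Roch shows that $\dim\Hom(T_i,T_j)$ is a positive multiple of $\mu(T_j)-\mu(T_i)$. So the slopes are non-decreasing, and members of equal slope are mutually orthogonal.

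We call the sum $T$ of $n$ consecutive members a \textbf{thread}. It is a tilting bundle, and $\Lambda=\End(T)$ has finite global dimension. This dimension is the largest $k$ for which $\Ext^k_\Lambda(\Lambda^*,\Lambda)=\Ext^{k-2}(T,T(H))$ is non-zero, so it is at most two.

\begin{lem}\label{lem:tilt}
There is a thread $T=\bigoplus T_i$ of a geometric helix, and in rank zero a choice of $s$ and $t$, such that the following holds.
\begin{enumerate}
\item[(a)] The $\nu$-semistable objects of class $v$ are the sheaves $F$ in $\MM_v$, and each $F(-H)$ is $\nu$-semistable.
\item[(b)] The bundles $T_i$ and $T_i(H)$ are $\nu$-semistable objects of $\CC$, and
\[
\nu\big(v(-H)\big)<\nu(T_i)<\nu(v)<\nu\big(T_i(H)\big).
\]
\item[(c)] In rank zero, there is a thread $U$ such that $U$ and $U(-H)[1]$ lie in $\CC_{<\nu(v(-H))}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rk v>0$. We first find a helix with $\nu(T_i)\ne\nu(v)$ for all $i$. If $X\ne\PP^2$, choose a divisor class $A\ne0$ with $A\cdot H=0$ and twist any geometric helix by $lA$. This preserves $\mu$, and $\chi(T_i(lA))\to-\infty$ because $A^2<0$. Only finitely many members have slope $\mu(v)$, so a large $l$ will do. On $\PP^2$, the helix $(\OO(i))$ works unless $\mu(v)$ is the slope of a line bundle. In that case, mutate it to a helix with ranks $2,5,29$, none of whose members has such a slope \cite{Rud}. This helix is again geometric \cite{BP}.

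Now reorder the members of equal slope, periodically, so that $\nu(T_i)$ is non-decreasing. By orthogonality, the result is a geometric helix. The last $n$ members with $\nu(T_i)<\nu(v)$ form the required thread.

Let $\rk v=0$ and $m=\nu(v)=e(v)/c(v)$, so that $\nu(v(-H))=m-1$. Take any geometric helix. Choose $t$ so that (L) applies to $v$ and to $T_1,\ldots,T_n$. It then applies to all their twists by multiples of $H$, which gives (a). Choose a rational number $s_0$ such that neither $s_0$ nor $2m-s_0$ is the slope $\mu$ of a member, and put $s=s_0-l$ for a large integer $l$.

Let $T$ consist of the members with $2m-s-1<\mu<2m-s$. For a bundle with $\mu>s$ we have
\[
\nu=\frac{\mu+s}{2}-\frac{t^2+\mu^2-2e/r}{2(\mu-s)},
\]
and $\mu^2-2e/r$ is invariant under twisting by $H$. For $T_i$ and $T_i(H)$, the second term tends to zero as $l\to\infty$. The first is independent of $l$, and lies in $(m-\frac12,m)$ and in $(m,m+\frac12)$, respectively. This gives (b).

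Let $U$ consist of the members with $s<\mu<s+1$. Then $U$ and $U(-H)[1]$ lie in $\CC$. An object of infinite slope is an extension of a zero-dimensional sheaf by the shift of a $\mu$-semistable sheaf of slope $s$. It has no non-zero map to $U$ or $U(-H)[1]$. So the Harder--Narasimhan slopes of these two objects are finite. They drop by one when $l$ grows by one, which gives (c).
\end{proof}

\begin{lem}\label{lem:heart}
Let $\HH\subseteq D^b(\Lambda)$ be the heart of a bounded t-structure whose objects have cohomology modules only in degrees $-1$ and $0$. Suppose that $\theta\ge0$ on $\HH$, and that every object of $\HH[-1]$ with $\theta=0$ is a module. Then $\TT$ and $\FF$ consist of the modules in $\HH$ and in $\HH[-1]$, respectively. In particular, the semistable modules are the objects of $\HH[-1]$ with $\theta=0$.
\end{lem}

\begin{proof}
By \cite[Lemma 1.1.2]{Pol}, the modules in $\HH$ and those in $\HH[-1]$ form a torsion pair. On the second class we have $\theta\le0$. On a non-zero member $G$ of the first we have $\theta>0$, since otherwise $G[-1]$ would be a module as well. Hence the two classes are contained in $\TT$ and $\FF$, respectively. As both pairs are torsion pairs, they agree.
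\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Put $\lambda_0=\nu(v(-H))$, $\lambda_1=\nu(v)$ and $\WW=\CC_{>\lambda_0}\cap\CC_{<\lambda_1}$. Let $F$ be in $\MM_v$ and $E\in\WW$. Then $\Ext^i(F,E)=0$ for $i\le0$. For $i\ge2$, this group is dual to $\Hom(E,F(-H)[2-i])=0$. So $-\RHom(\mathbb F,E)$ is the class of a vector bundle for every family $E$ in $\WW$, and $I_v$ maps to zero in $A^*(\MM_v)$. We prove the converse in three steps.

\emph{Step 1: Theorem \ref{thm:modules} applies.} Take $T$ from Lemma \ref{lem:tilt} and let $\Lambda=\End(T)$. The functor
\[
\Phi=\RHom(-,T[1])
\]
is an anti-equivalence from $D^b(X)$ to $D^b(\Lambda)$ which is compatible with families. Let $\HH_X$ be the heart generated by $\CC_{<\lambda_1}$ and $\CC_{\ge\lambda_1}[-1]$. Put $\HH=\Phi(\HH_X)$, so that $\HH[-1]=\Phi(\HH_X[1])$. Define $\theta$ by $\theta(\Phi E)=-\theta_{\lambda_1}(E)$. Then $\theta\ge0$ on $\HH$. The objects of $\HH[-1]$ with $\theta=0$ are the images of the semistable objects of slope $\lambda_1$.

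We have $T\in\HH_X$ and $T(H)\in\HH_X[1]$. By Serre duality, $\Hom(E,T[j])$ is dual to $\Hom(T(H),E[2-j])$. For $E\in\HH_X$, it therefore vanishes unless $j\in\{0,1\}$. For $E$ semistable of slope $\lambda_1$, it vanishes unless $j=1$, by Lemma \ref{lem:tilt}(b). So Lemma \ref{lem:heart} applies.

Thus $\Phi$ identifies $\MM_v$ with a stack $\MM_d$. Using the basis $(T_i)$, we identify $\DD_v$ with $\DD_d$. Condition (A) holds as $\Lambda=\Phi(T[1])\in\HH[-1]$. For (B), let $\Phi G\in\FF$, so that $G\in\HH_X[1]$. Then $\Ext^2(\Phi G,\Phi F)=\Ext^2(F,G)$ is dual to $\Hom(G,F(-H))$. This vanishes because $F(-H)\in\HH_X$. By Theorem \ref{thm:modules}, it remains to show $J_d\subseteq I_v$.

\emph{Step 2: stable framed modules give objects of $\WW$.} Let $P\to\Phi G$ be stable. Its kernel lies in $\FF$ by (A), and its cokernel lies in $\TT$. So its cone is $\Phi E$ for some $E\in\HH_X$. There is a triangle
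\[
T'\to E\to G\to T'[1],
\]
where $T'$ is a sum of copies of the $T_i$ and $G\in\HH_X[1]$. Take cohomology with respect to $\CC$. As $H^1(G)=0$, we get $H^1(E)=0$, that is, $E\in\CC_{<\lambda_1}$. We also get an exact sequence $T'\to E\to H^0(G)\to0$. Both $T'$ and $H^0(G)$ lie in $\CC_{>\lambda_0}$, which is closed under quotients and extensions. Hence $E\in\WW$.

In a family, $K=P-\Phi G$ is the class of $\Phi(E[1])$. Thus $\pair{K,V}=-\RHom(\mathbb F,E)$ and $J_d(K)=I(E)$.

\emph{Step 3: $I(E)\subseteq I_v$ for every family $E$ in $\WW$.} Let $w$ be the class of $E$. We use induction on $\mathrm{den}(w)$, which takes positive values in a discrete set.

We first check that Proposition \ref{prop:red} applies to $\WW$, with $E^+$ and $E^-$ the parts of $E$ of slope greater and less than $\lambda$. Here $\lambda>\lambda_0$ is obtained from $\nu(w)$ by subtracting a small positive irrational number.

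In positive rank, we use the torsion pair $(\CC_{>\lambda},\CC_{<\lambda})$ and $\rho=-\theta_\lambda$. The sheaves in $\WW$ with a given Hilbert polynomial form a bounded family \cite[Thm.\ 3.3.7]{HL}. So they have finitely many Harder--Narasimhan types.

In rank zero, take $U$ from Lemma \ref{lem:tilt}(c). For every $\lambda'\ge\lambda_0$, the heart generated by $\CC_{>\lambda'}$ and $\CC_{\le\lambda'}[1]$ contains $U[1]$ and $U(-H)[2]$. By Serre duality, $\RHom(U,-)$ maps it to complexes in degrees $-1$ and $0$. Take $\lambda'=\lambda_0$. As $U\in\CC$, we see that $\RHom(U,-)$ identifies $\WW$ with an extension-closed class of $\End(U)$-modules. In particular, the objects of $\WW$ of class $w$ have finitely many Harder--Narasimhan types. Now take $\lambda'=\lambda$. No object has slope $\lambda$, so Lemma \ref{lem:heart} applies to $\theta_\lambda$. It shows that the torsion pair defined by $\theta_\lambda$ on modules cuts the objects of $\WW$ at the slope $\lambda$, as required.

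By the finiteness just noted, we can choose $\lambda$ so close to $\nu(w)$ that every object of class $w$ in $\WW\cap\CC_{>\lambda}$ is semistable. Apply Proposition \ref{prop:red} to the subvarieties of the base. With the Whitney formula, it gives
\[
I(E)\subseteq\sum_l\big(I(E_l)+I(Q_l)\big)
\]
for families $E_l$ in $\WW\cap\CC_{>\lambda}$ and $Q_l$ in $\WW\cap\CC_{<\lambda}$ whose classes add up to $w$. If $Q_l=0$, then $E_l$ is semistable and $I(E_l)\subseteq I_v$. Otherwise $E_l\ne0$ as well, since $\nu(w)>\lambda$. Both families then have a smaller denominator, and the induction hypothesis applies.
\end{proof}

\subsection{Two examples on the plane}

Let $X=\PP^2$, so that $\OO(H)=\OO(3)$. First let $v$ be the class of an ideal sheaf $\mathcal I$ of finite colength. Corollary \ref{cor:fine} presents the integral Chow ring of the Hilbert scheme of points. The test objects are the semistable sheaves whose reduced Hilbert polynomial lies strictly between those of $\mathcal I(-3)$ and $\mathcal I$. For colength one, the test sheaves $\OO(-1)$, $\OO(-2)$ and $\OO(-3)$ give bundles of ranks $1$, $1$ and $0$. Their relations leave the polynomial ring in two first Chern classes $x$ and $y$. The test sheaf $\Omega(1)$ has class $3\OO(-1)-\OO(-2)$ and gives a bundle of rank two with $c_3=(x-y)^3$. We recover $A^*(\PP^2\times B\mathbb G_m)=\Z[x,y]/(x-y)^3$.

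Next let $v$ be the class of a one-dimensional sheaf of degree $d$ and Euler characteristic $\chi$. A test object which is itself a one-dimensional sheaf, with invariants $(d',\chi')$, satisfies
\[
\frac{\chi}{d}-3<\frac{\chi'}{d'}<\frac{\chi}{d}.
\]
Families of such sheaves give generalized Mumford relations of the kind studied in \cite{KLMP}. Theorem \ref{thm:surface} shows that a complete system is obtained, for all $d$ and $\chi$, once the other Bridgeland semistable objects in the same range of slopes are admitted. In particular, by Corollary \ref{cor:fine}, the relations on $M_{5,1}$ which were left unexplained in \cite{KLMP} are consequences of Mumford relations for such objects.

\end{document}
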